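# The Bayesian Price of Anarchy of the Generalized Second-Price Auction Is Exactly e/(e−1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case efficiency of the generalized second-price (GSP) auction in the standard Bayesian model, where values and quality factors may be arbitrarily correlated and bidders do not bid above their values. The price of anarchy was known to lie between 1.259 and 2.927. We prove that it equals $e/(e-1)\approx1.582$, and that the price of stability has the same value. We also determine the price of anarchy of coarse equilibria, which describe no-regret bidding with changing values. It is a strictly larger constant, approximately 1.763. The proofs carry Dobzinski and Shaulker's analysis of bilateral trade with correlated values over to position auctions.

## 1. Introduction

GSP is the classical auction for sponsored search. With complete information it has an efficient equilibrium [5, 11], but under uncertainty an efficient equilibrium need not exist [6]. The *price of anarchy* is the worst-case ratio between optimal welfare and the welfare of the worst equilibrium. The *price of stability* uses the best equilibrium instead.

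### Previous results

Paes Leme and Tardos [9] bounded the Bayesian price of anarchy by 8 for independent values. Lucier and Paes Leme [8] obtained 3.16 for independent values and 4 for correlated values. Caragiannis, Kaklamanis, Kanellopoulos and Kyropoulou [2] improved the former to 3.037.

The best bound we know of is **2.927**, due to Caragiannis et al. [3]. It allows correlated values and quality factors, and it extends to no-regret learning. For complete information, [3] gives 2.310 for mixed and coarse correlated equilibria, and places the pure price of anarchy between 1.259 and 1.282. We know of no Bayesian lower bound above 1.259 in this model.

These results assume, as we do, that nobody bids above her value. Recently, Kroll, Schäfer and Tsikiridis [7] showed that 2.310 is tight for complete-information coarse correlated equilibria when no-overbidding is imposed only *in expectation*. Theorem 3 below shows that under the original assumption the answer is much smaller.

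### New results

| Setting | Previous | This paper |
|---|---|---|
| Bayes–Nash, price of anarchy | between 1.259 and 2.927 | **exactly $e/(e-1)$** |
| Bayes–Nash, price of stability | at most 2.927 | **exactly $e/(e-1)$** |
| Coarse equilibria with uncertain values | at most 2.927 | **exactly $1/\lambda\approx1.763$** |
| Complete information, mixed and correlated equilibria | at most 2.310 | at most $e/(e-1)$ |
| Complete information, coarse correlated equilibria | at most 2.310 | at most $1/\lambda$ |

### The idea and its sources

Dobzinski and Shaulker [4] study a buyer of value $v$ who makes her best take-it-or-leave-it offer to a seller. If her expected profit is $u$, optimality forces the seller's conditional distribution function below the *equal-profit curve* $u/(v-s)$. So trade can fail often only if the seller's value is substantial, and that value counts as welfare. This gives the ratio $e/(e-1)$ under any correlation, and the equal-profit distribution is the worst case.

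We view GSP as a collection of such trades. At each cutoff between slots, a bidder who is wrongly below the cutoff is a buyer, and one who is wrongly above it is a seller. Integrating the equal-profit bound amounts to testing a random offer with density $1/(v-s)$. This is the first-price deviation of Syrgkanis and Tardos [10], and similar deviations appear in [3, 8].

The difficulty is that a bidder does not know her role. The same deviation must make her a good buyer and preserve her contribution as a seller. We achieve both by making the random offer only when it *raises* her current bid. Upward deviations were used for first-price auctions by Bergemann, Brooks and Morris [1]. Our lower bounds make GSP simulate many copies of the worst-case instance of [4].

## 2. Model and statements

There are $n$ bidders and $n$ slots with click-through rates $\alpha_1\ge\dots\ge\alpha_n\ge0$. Bidder $i$ has a value per click $v_i\ge0$ and a quality factor $\gamma_i\ge0$, and she bids $b_i\in[0,v_i]$. Her *effective value* is $w_i=\gamma_iv_i$ and her *effective bid* is $a_i=\gamma_ib_i$.

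GSP ranks bidders by effective bid, breaking ties by a fixed order. If bidder $i$ has rank $j$, her *price* is the next effective bid $a_{(j+1)}$, with $a_{(n+1)}=0$. She pays $\alpha_ja_{(j+1)}$ and has utility
$$u_i=\alpha_j\,(w_i-a_{(j+1)}).$$
The welfare is $\mathrm{SW}=\sum_i\alpha_{\mathrm{rank}(i)}w_i$. The optimum $\mathrm{OPT}$ is obtained by ranking bidders by effective value.

An overbid either gives the same outcome as a truthful bid or gives nonpositive utility. We therefore need only consider deviations in $[0,v_i]$, and these always give nonnegative utility.

In the Bayesian game, $(v,\gamma)$ has an arbitrary joint distribution with $\mathbb E[\mathrm{OPT}]<\infty$, and bidder $i$ observes $v_i$. Our upper bounds cover broader notions than Bayes–Nash equilibrium. A joint distribution of $(v,\gamma,b)$ is

- a **correlated equilibrium** if no bidder gains in expectation by replacing $b_i$ with a function of $(v_i,b_i)$;
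- a **coarse equilibrium** if no bidder gains in expectation by replacing $b_i$ with a function of $v_i$.

Every pure or mixed Bayes–Nash equilibrium induces a correlated equilibrium, even if bidders receive additional private signals.

**Theorem 1.** *Every correlated equilibrium, and hence every Bayes–Nash equilibrium, satisfies* $\mathbb E[\mathrm{SW}]\ge(1-1/e)\,\mathbb E[\mathrm{OPT}]$.

**Theorem 2.** *For every $\varepsilon>0$ there is an instance that has a pure Bayes–Nash equilibrium and in which every Bayes–Nash equilibrium satisfies* $\mathbb E[\mathrm{SW}]\le(1-1/e+\varepsilon)\,\mathbb E[\mathrm{OPT}]$. *The instance has finitely many value profiles, click-through rates in $\{0,1\}$, and all quality factors equal to 1.*

**Theorem 3.** *Let $\lambda\approx0.56713$ be the constant defined in Lemma 4.*

*(a) Every coarse equilibrium satisfies* $\mathbb E[\mathrm{SW}]\ge\lambda\,\mathbb E[\mathrm{OPT}]$. *Moreover, in any finite sequence of auctions with arbitrary values and quality factors,*
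$$\sum_{\text{rounds}}\mathrm{SW}\ \ge\ \lambda\sum_{\text{rounds}}\mathrm{OPT}-\sum_iR_i,$$
*where $R_i$ is bidder $i$'s regret against the best rule $b_i=zv_i$ with a fixed $z\in[0,1]$.*

*(b) For every $\varepsilon>0$ there is a coarse equilibrium, with all quality factors equal to 1, that satisfies* $\mathbb E[\mathrm{SW}]\le(\lambda+\varepsilon)\,\mathbb E[\mathrm{OPT}]$.

Throughout, $\ell=1-1/e$ and $x^+=\max\{x,0\}$.

## 3. Proof of Theorem 1

### 3.1 Reduction to identical slots

Fix a profile $(w,a)$, and give each bidder a random deviation $a_i'\in[0,w_i]$ that does not depend on $\alpha$. Define her *score* by
$$\Phi_i=(\text{payment of } i \text{ at } a)+\mathbb E\,u_i(a_i',a_{-i}).$$
Welfare is the sum of all payments and utilities, so
$$\sum_i\Phi_i=\mathrm{SW}+\sum_i\big(\mathbb E\,u_i(a_i',a_{-i})-u_i(a)\big).\tag{1}$$
If the equilibrium notion permits the deviations, the last sum has nonpositive expectation in equilibrium. To guarantee a fraction $c$ of the optimum, it therefore suffices to prove
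$$\sum_i\Phi_i\ge c\cdot\mathrm{OPT}\quad\text{for every profile with } a\le w.\tag{2}$$

Ranks, prices and the optimal ranking do not depend on $\alpha$, so both sides of (2) are linear in $\alpha$. Every $\alpha$ is a nonnegative combination of vectors $(1,\dots,1,0,\dots,0)$. By this standard decomposition, it suffices to prove (2) for $m$ slots of rate 1, for each $m$.

Relabel the bidders by rank, so that $a_1\ge\dots\ge a_n\ge a_{n+1}=0$. Call the bidders in $W=\{1,\dots,m\}$ *winners* and the others *losers*. Let $\tau=a_m$, and let $O$ be a set of $m$ bidders with the highest effective values. Give each bidder a *target*:
$$
\begin{array}{c|cccc}
i\in & W\cap O & W\setminus O & O\setminus W & \text{the rest}\\ \hline
\text{target} & cw_i & \tau & cw_i-\tau & 0
\end{array}\tag{3}
$$
Since $|W\setminus O|=|O\setminus W|$, the targets sum to $c\cdot\mathrm{OPT}$.

### 3.2 The upward offer

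Let $Z$ have density $1/(1-z)$ on $[0,\ell]$. For $t\ge0$,
$$\mathbb E\big[(1-Z)\mathbf 1\{Z>t\}\big]=(\ell-t)^+.\tag{4}$$
Bidder $i$ deviates to $\max\{b_i,Zv_i\}$. This uses only $v_i$, $b_i$ and independent randomness, so it is permitted in a correlated equilibrium. In effective terms, $a_i'=\max\{a_i,Zw_i\}$.

**Losers.** If $Zw_i>\tau$, a loser bids $Zw_i$, wins, and pays at most $Zw_i$. By (4),
$$\Phi_i\ge(\ell w_i-\tau)^+.$$

**Winners.** If $Zw_i\le a_i$, nothing changes, and her old payment plus her new utility equals $w_i$. Otherwise she still wins and pays at most $Zw_i$. In both cases, old payment plus new utility is at least $(1-Z)w_i$. By (4), $\Phi_i\ge\ell w_i$.

If $a_i\le\ell w_i$, this also gives $\Phi_i\ge a_i$. If $a_i>\ell w_i$, the deviation never changes her bid, so $\Phi_i=w_i\ge a_i$. Since $a_i\ge\tau$, every winner satisfies
$$\Phi_i\ge\max\{\ell w_i,\tau\}.$$

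Every bidder therefore meets her target in (3) with $c=\ell$. This proves (2), and with it Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 The instance

Fix an integer $r\ge2$. Put $k=r^2$, $h=\ell/r$, and $s_j=jh$ for $0\le j\le r$. Let $S$ take values in $\{s_0,\dots,s_r\}$, with distribution function $F$ given by
$$F_0:=F(0)=\frac{1+h}{e},\qquad F_j:=F(s_j)=\frac1{e(1-s_j)}\quad(1\le j\le r).$$
These numbers increase to $F_r=1$. This is the equal-profit distribution of [4], discretized and tilted so that the offer 0 is strictly best for a buyer of value 1. As $r\to\infty$,
$$F_0\to\frac1e,\qquad \mathbb E[S]=\ell-h\sum_{j<r}F_j\ \to\ \ell-\int_0^\ell\frac{ds}{e(1-s)}=1-\frac2e.\tag{5}$$

There are $k$ slots of rate 1, and all other slots have rate 0. There are $k$ bidders of value 1, called *buyers*. There are also $k^3$ bidders with the common value $S$, called *sellers*. Buyers precede sellers in the tie-breaking order. Always $\mathrm{OPT}=k$.

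### 4.2 A pure equilibrium exists

Let every seller bid $S$. Let the first $k-r$ buyers in the tie-breaking order bid 0, and let the remaining buyers bid $s_1,\dots,s_r$ in that order.

A winning seller has another seller ranked below her, so she pays $S$. A seller who lowers her bid loses. Sellers therefore best respond.

A buyer wins exactly when her bid is at least $S$. A buyer who bids 0 has expected utility $U_0=F_0$. For $j\ge1$, the buyer who bids $s_j$ pays $\max\{S,s_{j-1}\}$ when she wins, so her expected utility is
$$U_j=F_j(1-s_j)+hF_{j-1}=1/e+hF_{j-1}.$$
Thus $1/e\le U_0\le U_1\le\dots\le U_r$.

Suppose a buyer moves from $s_j$ to $y$, and let $s_l$ be the largest grid point not exceeding $y$. She now wins exactly when $S\le s_l$.

- If $l=0$, she gets at most $U_0$.
- If $1\le l\le j$, she pays at least $\max\{S,s_{l-1}\}$ when she wins, so she gets at most $U_l$.
- If $l>j$, she outranks the buyer who bids $s_l$, by the tie-breaking order if $y=s_l$. She gets at most $F_l(1-s_l)=1/e$.

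None of these exceeds $U_j$, so the profile is an equilibrium.

### 4.3 Every equilibrium is inefficient

Fix any Bayes–Nash equilibrium, possibly mixed, and put $\xi=1/k$. Let $Y_i$ be buyer $i$'s bid, and let $X_i$ indicate that she wins. Her value is constant, so $Y_i$ is independent of $S$.

**Step 1: competition among sellers enforces the threshold $S$.** Let $B$ be the event that the $k$th highest bid is less than $S-\xi$. A seller who deviates to $(S-\xi)^+$ earns at least $\xi$ on $B$. So each seller's equilibrium utility is at least $\xi\Pr[B]$. The sellers' total utility is at most $k$, which gives $k^3\xi\Pr[B]\le k$. Hence
$$\Pr[B]\le\xi,\qquad X_i\le\mathbf 1\{S\le Y_i+\xi\}+\mathbf 1_B.\tag{6}$$

**Step 2: almost all buyers bid almost zero.** A buyer who bids $\xi$ wins whenever $S=0$. Her equilibrium utility is therefore at least $F_0-\xi$.

Each winning buyer, except the lowest-ranked one, pays at least the bid of the next winning buyer. So the buyers pay at least $\sum_iX_iY_i-1$ in total, and
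$$k(F_0-\xi)\le1+\sum_i\mathbb E[X_i(1-Y_i)].\tag{7}$$

Consider a bid $y\in[0,1]$. If $y+\xi<h$, then $(1-y)F(y+\xi)\le F_0$. Otherwise, let $s_j$ be the largest grid point not exceeding $y+\xi$. Then $j\ge1$, and
$$(1-y)F(y+\xi)\le(1-s_j+\xi)F_j\le 1/e+\xi=F_0-h/e+\xi.$$
Let $q_i=\Pr[Y_i+\xi\ge h]$. By (6) and independence,
$$\mathbb E[X_i(1-Y_i)]\le F_0-q_ih/e+2\xi.$$
Substituting into (7) gives $\frac1k\sum_iq_i\le4e\xi/h=4e/(\ell r)$.

**Step 3: welfare.** By (6), $\mathbb E[X_i]\le F_0+q_i+\xi$. Also $\mathrm{SW}\le kS+\sum_iX_i$. Therefore
$$\frac{\mathbb E[\mathrm{SW}]}{k}\le\mathbb E[S]+F_0+\frac{4e}{\ell r}+\frac1{r^2}.$$
By (5), the right side tends to $1-1/e$. ∎

## 5. Proof of Theorem 3

In a coarse equilibrium a deviation cannot depend on the current bid, so the upward offer is unavailable. We reshape the offer distribution instead.

### 5.1 The constant

Given $x_1$ and $x_2$, define
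$$\delta=-x_1\ln x_1,\quad\kappa=1-\delta,\quad\eta=\delta(1-x_2),\quad x_3=\eta/\kappa,\quad\lambda=\kappa-\eta,$$
$$L=\ln(x_1/x_2),\qquad L'=\ln(x_2/x_3).$$

**Lemma 4.** *There is a point $(x_1,x_2)\in[0.660,0.661]\times[0.420,0.421]$ at which*
$$L'=L+x_2-x_3\qquad\text{and}\qquad\lambda=1-x_1+\delta L+\eta L'.\tag{8}$$

*Proof.* Throughout the rectangle,
$$0.273<\delta<0.275,\quad0.158<\eta<0.160,\quad0.217<x_3<0.220,\quad0.566<\lambda<0.568.\tag{9}$$
Let $f=L'-L-x_2+x_3$ and $g=1-x_1+\delta L+\eta L'-\lambda$. Differentiating gives
$$\frac{\partial f}{\partial x_1}=\frac{(1-x_3)(1+\ln x_1)}{\delta\kappa}-\frac1{x_1}>2-1.6>0,\qquad\frac{\partial g}{\partial x_2}=-\delta(1+L')<0.$$
To five decimal places, $(f,g)=(-0.00160,-0.00082)$ at $(0.661,0.420)$, and $(f,g)=(0.00272,0.00026)$ at $(0.660,0.421)$.

It follows that $f<0$ on the side $x_2=0.420$ and $f>0$ on the side $x_2=0.421$. Likewise, $g>0$ on the side $x_1=0.660$ and $g<0$ on the side $x_1=0.661$. By the Poincaré–Miranda theorem, two continuous functions with this sign pattern have a common zero in the rectangle. ∎

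Fix such a point. The proof below works for any choice, so $\lambda$ does not depend on it. Numerically, $x_1\approx0.66034$, $x_2\approx0.42041$, $x_3\approx0.21879$ and $\lambda\approx0.56713$.

Put $t_j=1-x_j$. Then $0<t_1<t_2<t_3<1$ and $\lambda=\kappa t_3$.

### 5.2 The offer distribution

From now on, let $Z$ have the tail
$$G(t)=\Pr[Z>t]=\begin{cases}1+\ln(1-t),&0\le t\le t_1,\\ 1-\delta/(1-t),&t_1\le t\le t_2,\\ \kappa-\eta/(1-t),&t_2\le t\le t_3,\\ 0,&t\ge t_3.\end{cases}$$
The definitions of $\delta$, $\eta$ and $x_3$ make $G$ continuous. It decreases from 1 to 0.

**Lemma 5.** *For all $0\le s\le t$:*

1. $\mathbb E[(1-Z)\mathbf 1\{Z>t\}]\ge\lambda-t$;
2. $(1-t)G(t)\ge\kappa-t$;
3. $\mathbb E[(1-\min\{Z,t\})\mathbf 1\{Z>s\}]\ge\lambda-\kappa t+(t-s)/3$.

*Proof.* Let $\rho(z)=-(1-z)G'(z)$. On the four pieces, $\rho$ equals $1$, $\delta/(1-z)$, $\eta/(1-z)$ and $0$. By (9), $1/3\le\rho\le1$ on $(0,t_3)$. By (8),
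$$\int_0^{t_3}\rho=1-x_1+\delta L+\eta L'=\lambda.$$
The left side of item 1 is $\lambda-\int_0^t\rho$, which is at least $\lambda-t$.

Let $A(t)=(1-t)G(t)$. Its slopes on the four pieces are $-2-\ln(1-t)$, $-1$, $-\kappa$ and $0$. These are nondecreasing, so $A$ is convex. It equals $\kappa-t$ on the second piece and $\lambda-\kappa t$ on the third. By convexity, it is at least both of these linear functions everywhere. This proves item 2.

The left side of item 3 equals $\int_s^t\rho+A(t)$. If $t\le t_3$, the claim follows from $\rho\ge1/3$ and $A(t)\ge\lambda-\kappa t$. If $t>t_3$, the left side is at least
$$\frac{t_3-s}3\ \ge\ \frac{t-s}3-\kappa(t-t_3)=\lambda-\kappa t+\frac{t-s}3.\qquad∎$$

### 5.3 Proof of part (a)

Bidder $i$ deviates to $Zv_i$, so $a_i'=Zw_i$. We prove (2) with $c=\lambda$. Both claims of part (a) then follow from (1), by taking expectations or by summing over rounds.

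Use the notation of Section 3.1, and put $p=a_{m+1}\le\tau$. We apply Lemma 5 after dividing bids by $w_i$. The resulting bounds are trivial when $w_i=0$.

A deviating winner still wins if $Zw_i>p$, and a deviating loser wins if $Zw_i>\tau$. By item 1 of Lemma 5,
$$\Phi_i\ge a_{i+1}+(\lambda w_i-p)^+\quad(i\le m),\qquad\Phi_i\ge(\lambda w_i-\tau)^+\quad(i>m).\tag{10}$$

We also claim that
$$\Phi_m\ge\max\{p,\kappa\tau\}.\tag{11}$$
The bound $\Phi_m\ge p$ is part of (10). If $\tau\le t_3w_m$, then (10) gives $\Phi_m\ge\lambda w_m\ge\kappa\tau$. Otherwise $Zw_m<\tau$ always, so whenever $Zw_m>p$, bidder $m$ keeps slot $m$ at price $p$. Item 2 then gives
$$\Phi_m\ge p+(w_m-p)\,G(p/w_m)\ge\kappa w_m\ge\kappa\tau.$$

**Case 1: $W\cap O\ne\emptyset$.** By (10), every bidder meets her target in (3), except possibly bidder $m$ when $m\notin O$. She then falls short by at most $\tau-p$. But in that situation some $i<m$ lies in $O$, and (10) gives $\Phi_i\ge\lambda w_i+\tau-p$. This surplus covers the shortfall.

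**Case 2: $W\cap O=\emptyset$.** A deviating loser pays at most $\min\{Zw_i,a_1\}$. By item 3 and (10), each $i\in O$ satisfies
$$\Phi_i\ge\lambda w_i-\theta,\qquad\text{where }\ \theta=\min\Big\{\tau,\ \big(\kappa-\tfrac13\big)a_1+\tfrac13\tau\Big\}.$$
It remains to show that $\sum_{i\le m}\Phi_i\ge m\theta$.

If $m=1$, then $a_1=\tau$ and $\theta=\kappa\tau$, so this follows from (11).

Suppose $m\ge2$. For $1<i<m$, (10) gives $\Phi_i\ge\tau\ge\theta$. So we need only show that $\Phi_1+\Phi_m\ge2\theta$. When bidder 1 deviates, she pays at most $\min\{Zw_1,a_2\}$. By item 3,
$$\Phi_1\ge a_2+\lambda w_1-\kappa a_2+\frac{a_2-p}3\ge\lambda a_1+\delta\tau+\frac{\tau-p}3.$$
By (11), $\Phi_m\ge\frac13p+\frac23\kappa\tau$. Adding the two bounds gives
$$\Phi_1+\Phi_m\ge\lambda a_1+(1+\delta/3)\,\tau.$$
On the other hand, weighting the two terms that define $\theta$ by $3/5$ and $7/5$ gives
$$2\theta\le\tfrac75\big(\kappa-\tfrac13\big)a_1+\tfrac{16}{15}\tau.$$
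By (9), $\frac75(\kappa-\frac13)<0.56<\lambda$ and $\frac{16}{15}<1+\delta/3$. Hence $\Phi_1+\Phi_m\ge2\theta$. ∎

### 5.4 Proof of part (b)

We first build an example that uses quality factors, and then remove them.

Let $M\ge20$ be an integer and put $k=M^2$. The rates are $\alpha_1=M$ and $\alpha_2=\dots=\alpha_{k+1}=1$, and the remaining rates are 0. There are $k$ *buyers*, $k+1$ *sellers* and one *blocker*. Buyers precede sellers in the tie-breaking order.

We mix two kinds of profiles, with weights that need not sum to 1. Normalizing them affects neither the equilibrium conditions nor the welfare ratio. In each profile, the buyers' roles are assigned by a uniformly random permutation. Quality factors are 1 unless stated otherwise.

**Crowd profiles** have total weight $1/k$. Draw $S$ from the distribution with

- an atom of mass $x_2+4/M$ at 0,
- an atom of mass $x_1-x_2-4/M$ at $1/M$,
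- density $x_1/(1-s)^2$ on $(0,t_1)$, which has mass $1-x_1$.

This is again essentially an equal-profit distribution. For $z\in[0,1]$,
$$(1-z)\Pr[S\le z]\le\min\{x_1,1-z\},\qquad\mathbb E[S]=1-x_1-\delta+O(1/M).\tag{12}$$
The blocker has value and bid 2. Each seller has value and bid $S$. All buyers have value 1. Of these, $M$ bid $1/M,2/M,\dots,1$, and the rest bid 0.

**Duel profiles** are indexed by $(t,p)\in[t_2,t_3]\times[t_1,t_2]$. They are weighted by the measure $\nu/M$, where
$$d\nu=\frac{dt\,dp}{L(1-t)(1-p)}.$$
One buyer, the *leader*, has value 1, quality factor $t$ and bid 1. Another, the *follower*, has value 1 and bid $pt$. Everyone else has value and bid 0. We will use the identities
$$\int_{t_1}^{t_2}\frac{dp}{1-p}=L,\qquad\int_{t_2}^{t_3}\frac{dt}{1-t}=L'<1,\qquad\int_{t_2}^{t_3}\frac{t\,dt}{1-t}=L,\tag{13}$$
the last of which follows from (8).

**The mixture is a coarse equilibrium.** The blocker and the sellers best respond in every profile. In a duel their values are 0. In a crowd, the blocker earns $M$ and would earn at most 2 in another slot. A seller with a slot of positive rate pays $S$, and by bidding less she gets no such slot.

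It remains to consider a buyer who bids a fixed $z\in[0,1]$ whenever her value is 1. We bound the gain in each role, however ties among buyers are broken. Every buyer has each role equally often, so it suffices to show that the weighted sum of these bounds is nonpositive.

In a crowd, a buyer who bids 0 earns 1 when $S=0$. If she bids $z$ instead, she never gets the top slot, she gets a slot of rate 1 only if $S\le z$, and her price is at least $z-1/M$. By (12), her expected gain is at most
$$\min\{x_1,1-z\}+\frac1M-x_2-\frac4M=t_2-\max\{t_1,z\}-\frac3M.$$
This bound is at least $-1$. Each of the $M$ buyers with a positive bid gains at most 1, which exceeds the bound by at most 2. Summing over the $k$ roles with weight $1/k$, crowds contribute at most
$$t_2-\max\{t_1,z\}-1/M.\tag{14}$$

In a duel, the leader earns $Mt(1-p)$. This is her best possible utility, because $M(1-p)\ge1$. She loses the top slot if $z<p$, so her gain is at most $1-Mt(1-p)\mathbf 1\{z<p\}$. The follower earns 1, and her gain is at most $M(1-t)\mathbf 1\{z\ge t\}$. Integrating against $\nu/M$ and using (13), duels contribute at most
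$$\big|[t_2,t_3]\cap[0,z]\big|-\big|[t_1,t_2]\cap(z,1]\big|+\frac{L'}M\ \le\ \max\{t_1,z\}-t_2+\frac1M,\tag{15}$$
where $|\cdot|$ denotes length. The bounds (14) and (15) sum to zero, so the mixture is a coarse equilibrium.

**Welfare.** In a crowd, $\mathrm{OPT}\ge k$ and $\mathrm{SW}\le3M+kS+k\mathbf 1\{S=0\}$. In a duel, $\mathrm{OPT}\ge M$ and $\mathrm{SW}=Mt+1$. By (12) and (13),
$$\frac{\mathbb E[\mathrm{SW}]}{\mathbb E[\mathrm{OPT}]}\le\frac{x_2+1-x_1-\delta+L}{1+L'}+O(1/M).$$
The fraction on the right equals $\lambda$. Indeed, (8) and the identity $\kappa(x_2-x_3)=x_2-\delta$ give
$$
\begin{aligned}
\lambda(1+L')&=(\lambda-\eta L')+\kappa L'\\
&=(1-x_1+\delta L)+\kappa(L+x_2-x_3)\\
&=1-x_1+L+x_2-\delta.
\end{aligned}
$$

**Removing the quality factors.** Give the leader value $t$, bid $t$ and quality factor 1. To keep her value from revealing her role, multiply all values and bids in every profile by a scale $\sigma\in[1,T]$, weighted by $d\sigma/\sigma^2$.

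For $\sigma\in(T,T/t_2]$, add scaled duel profiles only, weighted in the same way. In these extra profiles, replace the follower by a seller whose value and bid are both $\sigma pt$. That seller best responds, since she gets slot 2 for free and cannot reach slot 1.

Suppose a buyer deviates by bidding $z(x)\,x$ when her value is $x>0$. Utilities scale with $\sigma$, so gains are integrated against $d\sigma/\sigma$. This measure equals $dx/x$ both when $x=\sigma$ and when $x=\sigma t$.

- For $x\in[1,T]$, all the original roles occur with their original weights. The gain at $x$ is nonpositive by (14) and (15).
- For $x\notin[1,T]$, she is always a leader, and so she already best responds.

The new mixture is therefore a coarse equilibrium. Scales in $[1,T]$ multiply the weighted totals of $\mathrm{SW}$ and $\mathrm{OPT}$ by $\ln T$. The extra profiles contribute an amount independent of $T$. Taking first $M$ and then $T$ large proves part (b). ∎

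## 6. Scope

Theorems 1 and 2 settle the Bayesian price of anarchy and price of stability of GSP in the model of [3]. Theorem 3 shows that worst-case welfare is strictly lower for coarse equilibria than for Bayes–Nash equilibria.

Both lower bounds use correlation. Theorem 2 uses correlated values, and Theorem 3(b) also lets a bid be correlated with the other bidders' values, given the bidder's own value. For independent values, complete information, or narrower notions of coarse equilibrium, our upper bounds still hold, but we do not claim that they are tight. We do not improve the bound of 1.282 for pure equilibria with complete information.
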